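\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\O{{\cal O}}
\def\H{{\rm H}}
\def\GL{{\rm GL}}
\def\SL{{\rm SL}}
\def\Br{{\rm Br}}
\def\Pic{{\rm Pic}}
\def\Kum{{\rm Kum}}
\def\cB{{\cal B}}
\def\cC{{\cal C}}
\def\cD{{\cal D}}
\def\cG{{\cal G}}
\def\cH{{\cal H}}
\def\cK{{\cal K}}
\def\cL{{\cal L}}
\def\cN{{\cal N}}
\def\cQ{{\cal Q}}
\def\cV{{\cal V}}
\def\ov{\overline}
\def\Zh{\widehat{\Z}}

\title{Weak weak approximation on Kummer surfaces\\ of squares of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E$ be an elliptic curve over $\Q$ with a rational point of order $2$.
We prove that, apart from finitely many values of $j(E)$, the K3 surface
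$\Kum(E\times E)$ satisfies weak approximation away from a finite set of places,
as predicted by Skorobogatov's conjecture. The main step is to rule out small
orbits modulo every large prime, by a two-dimensional form of Stepanov's method.
\end{abstract}

\noindent Mathematics Subject Classification: 14G12, 14J28, 11G05, 11G25

\section*{Introduction}

Let $E$ be the elliptic curve $y^2=f(x)$, where $f(x)=x(x^2+ax+b)$ and $a,b\in\Z$.
The Kummer surface $X=\Kum(E\times E)$ is the minimal smooth projective model of
\begin{equation}
z^2=f(x_1)f(x_2). \label{X}
\end{equation}
Our main result (Theorem \ref{main}) is that there is a non-zero polynomial $\Phi$
in two variables with integer coefficients such that
$$X(\Q)\ \text{ is dense in }\ \prod_{p\,\nmid\,\Phi(a,b)}X(\Q_p).$$
It follows that $X$ satisfies weak weak approximation, that is, weak approximation
away from finitely many places, for all but finitely many values of $j(E)$
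(Corollary \ref{wwa}).

Ieronymou, Skorobogatov and Zarhin \cite{ISZ} used Kummer surfaces to find
diagonal quartics over $\Q$ with trivial Brauer group, and asked whether these
satisfy weak approximation. Behind their question is Skorobogatov's conjecture
\cite{Sk} that the rational points of a K3 surface are dense in its Brauer--Manin set.
The Brauer group of a K3 surface over $\Q$ is finite modulo constants \cite{SZ}, so the
conjecture predicts weak weak approximation as soon as there is a rational point.
We know of no K3 surface for which this has been proved in the literature.

Swinnerton-Dyer \cite{SD} proved $2$-adic density for some diagonal quartics.
Corvaja and Zannier \cite{CZ2} proved the Hilbert property, which is a
consequence of weak weak approximation, for $x^4+y^4=z^4+w^4$. Pannekoek \cite{Pa}
began the study of $p$-adic density on $\Kum(E\times E)$. The closest result to
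ours is due to Konstantinou, Navone and Spencer \cite{KNS}. They show that if $E$ as
above has no complex multiplication, then $X(\Q)$ is dense in $X(\Q_p)$ for each
large prime $p$ separately. For non-CM curves without rational $2$-torsion they
obtain simultaneous density at a specially chosen infinite set of primes. Their method
is to generate the local groups of a quadratic twist of $E$ by two rational points.
This is not possible for an arbitrary set of primes, because the product of
the local groups needs arbitrarily many generators.

We use transformations of $X$ instead. The group $\GL_2(\Zh)$ acts on each $X(\Q_p)$
and preserves the closure of $X(\Q)$. We adjoin a translation and one involution
$\sigma$ that does not come from $E\times E$, and prove that the resulting group
is transitive on $\prod_{p\in S}X(\Q_p)$. The study of orbits modulo $p$ follows
the plan of Bourgain, Gamburd and Sarnak \cite{BGS} for the Markoff surface.
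Their method leaves open the possibility of very small orbits for infinitely many $p$.
For the Markoff surface Chen \cite{Ch} excluded these by a congruence. We exclude
them by counting torsion points on the graph of $\sigma$
(Propositions \ref{family} and \ref{surface}). The counts combine Stepanov's method, as
applied to multiplicative subgroups in \cite{HK}, with a zero estimate in the
manner of Philippon \cite{Ph} and Faltings \cite{Fa}.

We have not computed $\Phi$, and we do not treat the real place or the primes dividing
$\Phi(a,b)$. Thus Skorobogatov's conjecture for $X$ remains open at finitely many places.
The question of \cite{ISZ} about diagonal quartics also remains open.

\section{An involution of the Kummer surface}

Let $K$ be an algebraically closed field of characteristic not $2$, and let $a,b\in K$
satisfy $ab(a^2-4b)\ne0$. In the {\em generic case} $a$ and $b$ are independent
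variables and $K=\ov{\Q(a,b)}$. Write $f(x)=x(x-\rho)(x-\rho')$ and $A=E\times E$.

The morphism $(x_1,x_2):X\to\P^1\times\P^1$ has degree $2$. It contracts the sixteen
{\em exceptional curves} $N_{uv}$ to the points $(u,v)$, where
$u,v\in\{\infty,0,\rho,\rho'\}$. Put $N=N_{\infty\infty}$. The complement of the
exceptional curves is $X_0=(A\setminus A[2])/\pm1$, and we write $\bar u$ for the image
in $X_0$ of $u\in A\setminus A[2]$. The group $\GL_2(\Z)$ acts on $A$ and on $X$.

Define
$$l_1=x_1+x_2+a,\qquad l_2=ax_1x_2+b(x_1+x_2),$$
$$l_3=\rho x_1-\rho'x_2,\qquad l_4=\rho'x_1-\rho x_2,\qquad \lambda=-bl_1/l_2.$$
A direct calculation gives
\begin{equation}
\begin{array}{ll}
\lambda x_1-\rho=-\rho(x_1-\rho')l_4/l_2,\quad&
\lambda x_1-\rho'=-\rho'(x_1-\rho)l_3/l_2,\\[2pt]
\lambda x_2-\rho=\rho(x_2-\rho')l_3/l_2,&
\lambda x_2-\rho'=\rho'(x_2-\rho)l_4/l_2.
\end{array}\label{id}
\end{equation}
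Hence $f(\lambda x_1)/f(x_1)=f(\lambda x_2)/f(x_2)$, and
$$\sigma:(x_1,\,x_2,\,y_1/y_2)\mapsto(\lambda x_1,\,\lambda x_2,\,y_1/y_2)$$
is a rational self-map of $X$. The field $K(X)$ is quadratic over $K(x_1/x_2,y_1/y_2)$,
so $\sigma$ is an involution. It is biregular because $X$ is a K3 surface, and it commutes
with the interchange of the factors of $A$. (It is a fibrewise inversion in Inose's
pencil. For the automorphism groups of such surfaces see \cite{KK}.)
It preserves the image $R\simeq\P^1$ of $E\times0$, on which it acts by
$x_1\mapsto-bx_1/(ax_1+b)$.

Each curve $l_i=0$ is the graph of a M\"obius transformation and crosses the branch locus
of $(x_1,x_2)$ transversally at some smooth point. So its strict transform $B_i\subset X$
is irreducible. We have $\sigma(B_2)=N$, and $\sigma(B_4)=N_{\rho\rho'}$ by (\ref{id}).
If $F_i$ is the class of a fibre of $x_i$, then
\begin{equation}
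B_2\sim F_1+F_2-N_{00}-N_{\rho\rho'}-N_{\rho'\rho}. \label{B2}
\end{equation}

A {\em coset} is a translate of an elliptic curve in $A$. For a coset $L$ let
$\ov L\subset X$ be its strict image, and let $d(L)$ be the sum of the degrees of
its two projections to $E$.

\begin{lem} \label{coset}
If $\sigma(\ov L)$ is an exceptional curve or the image of a coset, then
$L\cap A[2]\ne\emptyset$ and $d(L)\le4$. In particular, the number of such $L$ is
bounded by an absolute constant.
\end{lem}
{\em Proof} The image of a coset has intersection number $0$ or $1$ with each exceptional
curve. So $\ov L\cdot B_2=\sigma(\ov L)\cdot N\le1$. By (\ref{B2}) this number equals
$2d(L)$ if $L\cap A[2]=\emptyset$, and is at least $d(L)-3$ otherwise. QED

\begin{lem} \label{finite}
In the generic case every finite subgroup $H\not\subset E[2]$ of $E$ has a generating pair
$u=(P,Q)$ such that $\sigma(\bar u)$ is not of the form $\bar v$ with $v$ a torsion point.
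\end{lem}
{\em Proof} Suppose not. Write $H=\langle P\rangle\oplus\langle Q_0\rangle$, where the
order $m$ of $Q_0$ divides the order $n\ge3$ of $P$. Choose a place of $K$, trivial on
$\Q(b)$, that sends $a$ to $0$. The curve $E$ has good reduction there, so specialisation
is injective on the $x$-coordinates of torsion points.

Among the points $Q_0+jP$ there are two whose $x$-coordinates are distinct and do not have
the same specialisation as $-x(P)$. Indeed, for $m=1$ we can take $0$ and $P$, and for $m\ge2$
there are at least three $x$-coordinates to choose from. For both of these points $Q$
the value $\lambda(x(P),x(Q))$ specialises to $-1$. The two values of $\lambda x(P)$ are
$x$-coordinates of torsion points with the same specialisation, so they are equal.
But $\lambda(x(P),\cdot)$ is injective, since its determinant is a non-zero multiple
of $x(P)^2+ax(P)+b$. QED

\medskip

For an automorphism $\gamma$ of $X$ put
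$$Y(\gamma)=\{(u,v)\in(A\setminus A[2])^2:\ \gamma(\bar u)=\bar v\}.$$
The projections $\alpha=(\alpha_1,\alpha_2)$ and $\beta=(\beta_1,\beta_2)$ are \'etale double
covers of open subsets of $A$. Let $\iota_1$ and $\iota_2$ be the involutions that
change the sign of $u$ and of $v$, respectively. We shall use
$$\gamma_0=\sigma g_0,\qquad\gamma_1=\sigma g_1\sigma,$$
where $g_0(P,Q)=(2P+Q,P+Q)$ and $g_1(P,Q)=(P+Q,Q)$.

Since $d(g_0(E\times Q))=5$, Lemma \ref{coset} shows that $\alpha(Y(\gamma_0))$ meets every
curve $E\times Q$. Let $Y\subset Y(\gamma_0)$ be the inverse image of a symmetric affine
open subset of $\alpha(Y(\gamma_0))$ with the same property, and let
$C_Q=\alpha_2^{-1}(Q)\subset Y$. By the same lemma $\beta$ maps no component of $C_Q$ into
a coset. So no component is birational to $E$. It follows that {\em every $C_Q$ is
irreducible}, and so is $Y$.

\begin{lem} \label{stab}
The closure of $(\alpha_2,\beta)(Y)$ has finite stabiliser in $E\times A$.
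\end{lem}
{\em Proof} The identity component of the stabiliser is stable under $(-1,1)$, so it
contains $E\times0$ or lies in $0\times A$. The first case is impossible because $\beta$
is dominant. In the second case it stabilises the closure of a general $\beta(C_Q)$, so it is
trivial. QED

\begin{lem} \label{mix}
There is a smooth, projective and geometrically connected curve $C$ over $\Q(a,b)$,
birational to a curve in $Y(\gamma_1)$ stable under $\iota_1$ and $\iota_2$, such that
$(\alpha,\beta)^*:\Pic^0(A\times A)\to\Pic^0(C)$ is a closed embedding.
\end{lem}
{\em Proof} We first show that in the generic case $Y(\gamma_1)$ is connected and
$\H^1(A\times A,\Z/\ell)\to\H^1(Y(\gamma_1),\Z/\ell)$ is injective for all primes $\ell$.
If $\ell$ is odd and $\alpha^*\chi+\beta^*\chi'=0$, then applying $\iota_1$ gives
$\alpha^*\chi=\beta^*\chi'=0$. Thus $\chi=\chi'=0$, as $\alpha$ and $\beta$ have degree $2$.

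Let $\cK\subset K(X)^*/K(X)^{*2}$ be generated by $x_i$, $x_i-\rho$, $x_i-\rho'$ for $i=1,2$.
The composition of $[2]:A\to A$ with the quotient map to $X$ corresponds to the extension
$K(X)(\sqrt{\cK})$. So connectedness and the case $\ell=2$ both follow from
$\cK\cap\gamma_1^*\cK=1$, that is, from $\sigma^*\cK\cap g_1^*\sigma^*\cK=1$.

By (\ref{id}) the elements of $\sigma^*\cK$ have even valuation along every curve other
than the $N_{uv}$ and the $B_i$. Those with even valuation along all the $B_i$ form the group
$$\cK_0=\{1,\ x_1x_2,\ (x_1-\rho)(x_2-\rho'),\ (x_1-\rho')(x_2-\rho)\}.$$
We never have $g_1(B_j)=B_i$. Otherwise $x(P)$, $x(Q)$ and $x(P+Q)$ would have degree $2$
on $B_j$. So would $x(P-Q)$, since $B_j$ is stable under $Q\mapsto-Q$, and this
contradicts the parallelogram law. Hence
$\sigma^*\cK\cap g_1^*\sigma^*\cK\subset\cK_0\cap g_1^*\cK_0$. The non-trivial elements of
$\cK_0$ define classes $(\chi,\chi')\in\H^1(E,\Z/2)^2$, one for each $\chi\ne0$.
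As $g_1^*(\chi,\chi')=(\chi,\chi+\chi')$, the intersection is trivial.

Now $Y(\gamma_1)$ is a finite \'etale cover of an open subset of $X$. Let $C$ be the smooth
completion of the inverse image of a general hyperplane section. By the Lefschetz theorem
on fundamental groups $C$ is connected and $\H^1(A\times A,\Z/\ell)\to\H^1(C,\Z/\ell)$ is
injective for all $\ell$. QED

\medskip

Choose $Y$ over $\Q(a,b)$, together with a smooth projective compactification $\ov Y$ to
which $\alpha$, $\beta$, $\iota_1$, $\iota_2$ extend. For a suitable $\Phi\ne0$ divisible by
$2ab(a^2-4b)$, the objects $X$, $\sigma$, $Y$, $\ov Y$, $C$ extend over $\Z[a,b,1/\Phi]$
and keep the above properties in all fibres. We can also assume that the stabiliser in
Lemma \ref{stab} has bounded order.

From now on $K$ has characteristic $p$, and $\Phi(a,b)\ne0$ in $K$. All auxiliary choices
are made over $\Q(a,b)$ and then extended, so {\em implied constants do not depend on
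$a$, $b$ or $p$}. We shall enlarge $\Phi$ finitely many times. In particular, $p$ can be
assumed to exceed any given constant.

\section{Auxiliary sections and a zero estimate}

Let $U$ be the surface $Y$, one of the curves $C_Q$, or a fixed affine open subset of $C$ on
which $\alpha_1$ is \'etale. Let $d=\dim U$, and let $\ov U$ be the closure of $U$ in $\ov Y$ or $C$.
Fix an invariant vector field $\partial\ne0$ on $E$. On $Y$ it gives commuting
vector fields $D_1,D_2$, lifted by $\alpha$ from the two factors of $A$. The field $D_1$ is
tangent to the curves $C_Q$. On $C$ we let $D_1$ be the lift of $\partial$ by $\alpha_1$.
We use the fields $D_1,\ldots,D_r$, where $1\le r\le d$.

Fix generators of the ring $\O(U)$, and let $\O(U)_M$ be the space of polynomials of degree
at most $M$ in them. Then $\dim\O(U)_M\asymp M^d$, and each $D_i$ raises the degree by $O(1)$.
Let $h_0$ be an effective divisor supported outside $U$ that bounds the poles of the generators.
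Fix a very ample class $h$ such that $h-h_0$, $h-\alpha_j^*(0)$ and $h-\beta_j^*(0)$ are
globally generated. On $\ov Y$ we take $h$ to be invariant under $\iota_1$ and $\iota_2$.
For $C_Q$ all these data are restricted from $Y$.

Let $\varphi_1,\ldots,\varphi_g$ be some of the maps $\alpha_1,\alpha_2,\beta_1,\beta_2$, and let
$\psi_j:E\to E_j$ be separable isogenies. Put
$$G=E_1\times\cdots\times E_g,\qquad\psi=(\psi_j\varphi_j):\ov U\to G,\qquad
\theta=\theta_1+\cdots+\theta_g,$$
where $\theta_j$ is the inverse image of $0\in E_j$. Let $\partial_j=\psi_{j*}\partial$, and define
$u_{ij}\in\O(U)$ by $d\varphi_j(D_i)=u_{ij}\partial$. The vector fields
$$\cD_i=D_i+\sum_ju_{ij}\partial_j$$
on $U\times G$ commute, and are tangent to the fibres of the map
$$w:\ov U\times G\to G,\qquad w(y,z)=z-\psi(y).$$
The coefficients $u_{ij}$ do not depend on the isogenies, and this is what makes the method work.

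A {\em section of type $(M,J)$}, where $J\ge2$, is a non-zero element
$F\in\O(U)_M\otimes\H^0(G,J\theta)$. Let $Z_s\subset U\times G$ be the subscheme defined, in
local trivialisations, by the derivatives $\cD^\nu F$ with $|\nu|\le s$.

\begin{lem} \label{siegel}
There is a constant $c_0>0$ such that for $1\le M\le c_0J^{g/r}$ there is a section of type
$(M,J)$ with $U\times0\subset Z_{M-1}$.
\end{lem}
{\em Proof} Trivialise $J\theta$ near $0$. For $|\nu|<M$ the restriction of $\cD^\nu F$ to
$U\times0$ has degree $O(M)$. So we impose $O(M^{r+d})$ linear conditions on a space of
dimension $\gg M^dJ^g$. QED

\medskip

If $M<p$, then for such a section $F(y,\psi(y))$ vanishes to order at least $M$, in the
directions $D_1,\ldots,D_r$, at every $y\in U$ with $\psi(y)=0$.

Let $V\subset\ov U\times G$ be an irreducible closed subvariety of dimension $e$ that meets
$U\times G$. Put $\deg_iV=h^i\theta^{e-i}\cdot V$. Let $c(V)$ be the dimension of the span of
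the $\cD_i$ in the normal space of $V$ at a general point.

\begin{lem} \label{zero}
Let $F$ be a section of type $(M,J)$, where $24\le M<p$.

{\rm (a)} For $s\le M$ the scheme $Z_s$ is cut out by sections of $\cL=M'h+2J\theta$,
where $M'\ll M$.

{\rm (b)} There is a finite set $\cV$ of proper irreducible subvarieties of $\ov U\times G$, each meeting
$U\times G$, whose union contains $Z_{[M/2]}$, such that for all $e$ and $0\le i\le\min(d,e)$
\begin{equation}
\sum_{V\in\cV,\ \dim V=e}M^{c(V)}\deg_iV\ \ll\ M^{d-i}J^{g-e+i}. \label{bez}
\end{equation}
\end{lem}
{\em Proof} (a) Let $F'\in\H^0(G,J\theta)$. Since $\theta$ is symmetric, the theorem of the
cube identifies $F(y,z+t)F'(z-t)$ with an element of
$$\O(U)_M\otimes\H^0(G,2J\theta)\otimes\H^0(G,2J\theta).$$
Trivialise the last bundle near $t=0$. Apply at most $s$ of the operators $\cD_i$, with the
$\partial_j$ acting on $t$, and put $t=0$. We obtain elements of
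$\O(U)_{M'}\otimes\H^0(G,2J\theta)$. By the Leibniz rule they generate the ideal of $Z_s$
wherever $F'\ne0$. This proves (a), because $J\theta$ and $h-h_0$ are globally generated.

(b) Put $T=[M/12]$. Let $\cV$ consist of the closures of the varieties that are irreducible
components of both $Z_{jT}$ and $Z_{(j+1)T}$ for some $0\le j\le5$. A point of $Z_{6T}$
lies on a nested chain of components of $Z_{6T},\ldots,Z_T,Z_0$. These have dimension at
most $5$, so two consecutive ones coincide. Thus $\cV$ covers $Z_{6T}$.

Take such a $V$, and put $c=c(V)$. Let $\O_V$ be the local ring of $U\times G$ along $V$, with maximal
ideal $\mathfrak m$. After renumbering the fields we can find $f_1,\ldots,f_c\in\mathfrak m$
with $\cD_if_l\equiv\delta_{il}\bmod\mathfrak m$ for $i,l\le c$. Let $\mathfrak a_n$ be the ideal of functions
whose derivatives of order less than $n$ with respect to $\cD_1,\ldots,\cD_c$ lie in
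$\mathfrak m$. For $n<p$ the monomials of degree $n$ in the $f_l$ are linearly independent
in the $\O_V/\mathfrak m$-vector space $\mathfrak a_n/\mathfrak a_{n+1}$. The ideal of $Z_{jT}$
lies in $\mathfrak a_{T+1}$. Hence $Z_{jT}$ has length at least $\binom{T+c}{c}\gg M^c$ along $V$.

Now intersect $U\times G$ successively with $d+g-e$ general sections of $\cL$ vanishing on
$Z_{jT}$, discarding before each step the components contained in $Z_{jT}$. Every
$e$-dimensional component of $Z_{jT}$ occurs in the resulting cycle with multiplicity at least its
length. As $\cL$, $h$ and $\theta$ are nef, the value of $\deg_i$ on the closure of this cycle is at most
$\cL^{d+g-e}h^i\theta^{e-i}$. This gives (\ref{bez}). QED

\begin{lem} \label{sep}
If $(h+\theta+\psi^*\theta)^e\cdot V$ is less than a sufficiently small constant times $p$,
then the generic rank of $dw$ on $V$ equals $\dim w(V)$. The same holds for $(\alpha_2,w)$.
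\end{lem}
{\em Proof} The class $2\theta+2\psi^*\theta-w^*\theta=(z+\psi)^*\theta$ is nef. Choose a
transcendence basis of the function field of the image and extend it to one of $K(V)$, using
quotients of sections of $3w^*\theta$, $3\alpha_2^*(0)$ and $h$. The degree of $K(V)$ over the
field generated by this basis is less than $p$. So the extension is separable, and the
differentials of the basis elements are independent. QED

\medskip

By (\ref{bez}) the hypothesis holds for all $V\in\cV$ when $M$, $J$ and the degrees of the
$\psi_j$ are $O(p^{1/10})$.

For irreducible subvarieties $\Gamma\subset\ov U$ and $W\subset G$ let $V(\Gamma,W)$ be the
closure of
$$\{(y,\psi(y)+z):\ y\in\Gamma,\ z\in W\}.$$
Thus $V(\Gamma,0)$ is the graph of $\psi$ over $\Gamma$. If $r=d$ and Lemma \ref{sep} applies, then
\begin{equation}
\dim w(V)=e-d+c(V). \label{dimw}
\end{equation}
In particular, $c(V)=0$ then implies $V=V(U,w(V))$.

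\section{Points with coordinates in a finite subgroup}

Let $H\subset E(K)$ be a subgroup of order $k$. In the first three statements we take
$G=(E/H)^2$, and $\psi_1=\psi_2$ is the quotient map. Let $\varphi:U\to A$ be either
$\beta:C_Q\to A$, or one of the maps $\alpha,\beta$ on the chosen open subset of $C$. The closure of its
image is not a coset, so it is an ample curve of bounded degree.

\begin{lem} \label{low}
For every curve $W\subset G$ we have $\deg_0V(U,W)\gg k$.
\end{lem}
{\em Proof} This degree is twice the degree of the sum map $\ov U\times W\to G$, so it equals
$2\,\psi_*\ov U\cdot W$. Let $\theta_A=E\times0+0\times E$. For some bounded $n$ the class
$n\varphi_*\ov U-\theta_A$ has positive square and positive degree, hence is ample.
The direct image of $\theta_A$ in $G$ is $k\theta$, and $\theta\cdot W\ge1$. QED

\medskip

The next bound is an elliptic analogue of results of \cite{GV}, \cite{HK} and \cite{CZ1}.

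\begin{prop} \label{curve}
We have $|\varphi^{-1}(H\times H)|\ll k^{2/3}+k^2/p$.
\end{prop}
{\em Proof} Put $J=[\varepsilon\min(k^{1/3},p/k)]$, where $\varepsilon$ is a small constant.
If $J$ is bounded, the trivial estimate $O(k)$ suffices. Otherwise take $F$ from Lemma \ref{siegel}
with $d=r=1$, $g=2$ and $M=[c_0J^2]$. If $F(y,\psi(y))$ is not identically zero, it has
$O(M+kJ)$ zeros counted with multiplicity. The number of points is then $O(k/J)$, as required.

If it is identically zero, the graph of $\psi$ lies in some $V\in\cV$. If $e=1$, then
(\ref{bez}) gives $k\le\deg_0V\ll J^3$, which is false for small $\varepsilon$. If $e=2$, then
$\deg_1V\ge1$ and $M^{c(V)}\deg_1V\ll J$, so $c(V)=0$. Also $\deg_0V\ll M$.
Lemma \ref{sep} applies since $M+kJ\ll\varepsilon p$. Hence $V=V(U,W)$ for a curve $W$,
and Lemma \ref{low} gives $k\ll M$, which is false too. QED

\medskip

On average over the curves $C_Q$ one can do better. The exponent below is that of the
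Pach--Sharir theorem \cite{PS} for real curves with three degrees of freedom. That it should
be accessible in characteristic $p$ was suggested by Lewko's work \cite{Le} on lines.

\begin{prop} \label{family}
Let $k\le p^{1/10}$. For every finite set $\cQ\subset E(K)$ we have
$$|\{y\in Y:\ \alpha_2(y)\in\cQ,\ \beta(y)\in H\times H\}|\ll(k|\cQ|)^{4/5}.$$
\end{prop}
{\em Proof} Call $C_Q$ {\em rich} if it contains at least $n$ points of $\beta^{-1}(H\times H)$.
We show that for $n\ge c_2\sqrt k$, where $c_2$ is a large constant, there are $O(k^4/n^5)$
rich curves. Summing over $\cQ$ then gives the bound $O((k|\cQ|)^{4/5}+\sqrt k\,|\cQ|)$.
This suffices if $|\cQ|\le k^{3/2}$, and otherwise the trivial bound $2k^2$ does.

By Proposition \ref{curve} we can assume $n\ll k^{2/3}$. Take $F$ from Lemma \ref{siegel}
with $U=Y$, $r=1$, $(\varphi_1,\varphi_2)=\beta$, $J=[c_1k/n]$ and $M=[c_0J^2]$. On a rich curve
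$F(y,\psi(y))$ has degree $O(kJ)$ and at least $nM\gg c_1kJ$ zeros. We fix $c_1$ so large that it
must vanish identically. Then the graph of each rich curve lies in some $V\in\cV$. Note that
$$k^{1/3}\ll J\ll\sqrt k/c_2.$$

We claim that such a $V$ does not dominate $\ov Y$. Suppose it does, and let $e=3$. Then
$1\le\deg_2V\ll J/M^{c(V)}$, so $c(V)=0$. By Lemma \ref{sep} the image of $V$ under
$(\alpha_2,w)$ is a surface. Thus for general $Q$ the variety $V$ contains $V(C_Q,W)$ for some
curve $W$. Lemma \ref{low} gives $\deg_1V\gg k$, whereas $\deg_1V\ll M$ by (\ref{bez}).
This is impossible for large $c_2$.

Let $e=2$. The divisor $\alpha_2^*(Q)$ on $V$ contains the graph of a rich curve $C_Q$, so
$\deg_1V\ge k$. By (\ref{bez}) we again have $c(V)=0$. So the image of $V$ under $(\alpha_2,w)$
is a curve $T$ dominating $E$. Since the $C_Q$ are irreducible, $V$ is the only component of
$\ov Y\times_ET$ that dominates $T$. Therefore $\iota_2$ acts on $V$, fixing $w$ and changing the
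sign of $\psi$. For $t\in\Z$ the intersection number
$$q(t)=((\psi+tw)^*\theta)^2\cdot V$$
is thus an even polynomial in $t$ with non-negative values. Its coefficient of $t^4$ is zero,
because $w$ factors through $T$. Hence $\deg_0V=q(1)\ge q(0)\ge k^2$. But $\deg_0V\ll M^2$
by (\ref{bez}). This is impossible for large $c_2$, and the claim is proved.

So each of our varieties $V$ lies over a single curve $C_Q$, and we count them by (\ref{bez}).
If $e=1$, then $\deg_0V\ge k$, which allows $O(J^5/k)$ varieties. If $e=2$ and $c(V)=0$, then
$\deg_0V\gg k$ by Lemmas \ref{sep} and \ref{low}, which allows $O(J^4/k)$. In the remaining
cases we use $\deg_1V\ge1$, which allows $O(J^2)$. As $J^3\gg k$, the total is
$O(J^5/k)=O(k^4/n^5)$. QED

\medskip

The last estimate uses all four coordinates and both vector fields. For the application it is
essential that its exponent is less than $3/2$.

\begin{prop} \label{surface}
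Let $k\le p^{1/10}$, and let $n,n'\le\sqrt k$ be positive integers. The set
$$\Sigma=\{y\in Y:\ n\alpha(y)=0,\ n'\beta(y)=0\}$$
has $O(k^{1.485})$ elements.
\end{prop}
{\em Proof} We can assume that $k$ is large and, after passing to multiples, that
$n,n'\ge\sqrt k/2$. We take $U=Y$, $r=2$, and one of the maps
$$\psi=(n\alpha,n'\beta)\quad(g=4),\qquad\quad\psi=(n\alpha_2,n'\beta)\quad(g=3).$$
Accordingly $G=G'\times A$, where $G'$ is $A$ or $E$.

A curve $\Gamma\subset\ov Y$ contains $O(k\,h\cdot\Gamma)$ points of $\Sigma$. Since
$\beta^*\theta_A$ is big, a fixed multiple of it is linearly equivalent to $h+D$ with $D$ effective.
Call an irreducible curve $\Gamma$ meeting $Y$ {\em negligible} if it is a component of $D$, or if
$\alpha(\Gamma)$ and $\beta(\Gamma)$ are both cosets. By Lemma \ref{coset} the negligible curves
contain $O(k)$ points of $\Sigma$ in all. Every other curve satisfies
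\begin{equation}
\psi^*\theta\cdot\Gamma\gg k\,h\cdot\Gamma. \label{slope}
\end{equation}

{\em Step} 1. We show that $V=V(Y,W)$ satisfies

(i) $\deg_0V\gg k^2$ if $\dim W=0$;

(ii) $\deg_1V\gg k$ if $1\le\dim W<g$;

(iii) $\deg_0V\gg k^2$ if $\dim W=1$ and $g=4$.

\noindent Part (i) is clear. For a divisor class $\Delta$ on $G$ let $\Delta'$ and $\Delta''$ be
the inverse images on $G$ of its restrictions to $G'$ and $A$. Numerically we have
$\Delta+(1,-1)^*\Delta=2\Delta'+2\Delta''$.

For (ii), pull back $\theta^{\dim W+1}$ by the sum map $G\times W\to G$, and let $\Delta$ be its
direct image under the first projection. Then $\deg_1V=\psi^*\Delta\cdot h$. The class $\Delta$
is nef, and is positive on any coordinate axis that does not stabilise $W$. So one of the nef classes
$\Delta',\Delta''$ is non-zero. Since $h$ is invariant under $\iota_2$, we have
$\deg_1V=\psi^*(\Delta'+\Delta'')\cdot h\ge\min(n,n')^2$.

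For (iii), pull back $\theta^3$ by $(y,z)\mapsto\psi(y)+z$, and let $\Delta$ be its direct image under
$\ov Y\times G\to G$. Then $\deg_0V(Y,W)=\Delta\cdot W$ for every curve $W$. The class
$\Delta$ is nef and invariant under $(1,-1)$, so $\Delta=\Delta'+\Delta''$. We can therefore assume that
$W$ lies in one factor of $A\times A$, say the first, and that $\theta_j\cdot W\ge1$ for $j=1$ or $2$.
Then $\deg_0V\ge\theta_j\theta_3\theta_4\cdot V\ge n'^4$.

\smallskip

{\em Step} 2. We show that all but $O(k^{1.36})$ points of $\Sigma$ lie on a curve of degree
$O(k^{0.68})$. Take $F$ from Lemma \ref{siegel} with $g=4$, $J=[k^{0.32}]$ and $M=[c_0J^2]$.

Suppose that $F$ vanishes on the graph of $\psi$. Regard $F$ as a section of type $(M_1,J)$
with $M_1=[k^{0.65}]$. By Lemma \ref{zero} the graph lies in a variety $V$ satisfying (\ref{bez})
with $M_1$ in place of $M$. If $c(V)=0$, then (\ref{dimw}) and Step 1 give
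$k^2\ll M_1^2J^2$ for $e\le3$, and $k\ll M_1J$ for $e\ge4$. Both are false. So $c(V)\ge1$.
In particular, $V$ is not the graph, so $e\ge3$. Now $M_1\le M_1\deg_2V\ll J^{6-e}$ forces $e=3$,
and then $\deg_1V\ll J^2$.

On the other hand, let $V'$ be the image of $V$ in $\ov Y\times A$, where $A$ is the second factor of $G$.
It contains the graph of $n'\beta$. If it equals this graph, then $\deg_1V\ge\deg_1V'\gg k$.
Otherwise a general fibre of $V'\to A$ is a curve in $\ov Y$ of degree at most $\deg_1V$.
The image of this curve under $\beta$ contains a translate of $E[n']\times E[n']$, so it has
degree at least $n'^2$. In both cases $\deg_1V\gg k$, a contradiction.

Thus $F(y,\psi(y))$ defines a divisor $\sum m_i\Gamma_i$ on $\ov Y$ of degree $O(kJ)$, with
multiplicity at least $M$ at each point of $\Sigma$. The curves $\Gamma_i$ with $m_i\ge M/2$ have
total degree $O(k/J)$. Consider the other curves. Let $d_i=h\cdot\Gamma_i$, and let $\mu_i(y)$ be the
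multiplicity of $\Gamma_i$ at $y$. By B\'ezout's theorem and the genus formula,
$\sum_y\mu_i(y)\mu_j(y)\le d_id_j$ for $i\ne j$, and $\sum_y\mu_i(y)(\mu_i(y)-1)\ll d_i^2$. Hence
$$\sum_y\Big(\Big(\sum_im_i\mu_i(y)\Big)^2-\sum_im_i^2\mu_i(y)\Big)\ll(kJ)^2.$$
All the terms are non-negative. A point of $\Sigma$ that lies on no curve with $m_i\ge M/2$
contributes at least $M^2/2$. So there are $O(k^2/J^2)$ such points, which completes Step 2.

\smallskip

{\em Step} 3. Take a new section $F$ from Lemma \ref{siegel}, with $g=3$, $J=[k^{0.39}]$ and
$M=[c_0J^{3/2}]$. Let $\Gamma$ be a non-negligible component, meeting $Y$, of the curve from Step 2.

Suppose that the graph of $\Gamma\cap Y$ is not contained in $Z_{[M/2]}$. By Lemma \ref{zero} (a),
some section of $\cL$ in the ideal of $Z_{[M/2]}$ is non-zero on this graph. It vanishes
to order at least $M/2$ at the points of $\Sigma\cap\Gamma$. Hence
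$|\Sigma\cap\Gamma|\ll(kJ/M)\,h\cdot\Gamma\ll k^{0.805}\,h\cdot\Gamma$. Altogether these curves
contribute $O(k^{1.485})$ points.

The graph of each remaining $\Gamma$ lies in some $V\in\cV$, and it is enough to count the points
of $\Sigma\times0$ on these varieties $V$. We have $c(V)\ge1$, since otherwise (i) or (ii) would give
$k^2\ll M^2J$ or $k\ll MJ$. We prove below that

(A) $V$ does not contain $\ov Y\times0$;

(B) if $e=2$ and $c(V)=1$, then $V\cap(\ov Y\times0)$ is finite.

\noindent The set $V\cap(\ov Y\times0)$ is cut out on $V$ by sections of $3\theta$. By (A) and
B\'ezout's theorem it consists of $O(\deg_0V)$ points and a curve of degree $O(\deg_1V)$.
By (\ref{bez}) there are $O(MJ^2)=O(k^{1.365})$ such isolated points in all. If $e=1$, then $V$ is the
graph of $\Gamma$ and there is no curve. So by (B) a curve occurs only if $e\ge3$, or if
$e=c(V)=2$. By (\ref{bez}) these curves have total degree $O(J)$, so they contain $O(k^{1.39})$ points
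of $\Sigma\times0$. The proposition thus follows from (A) and (B).

\smallskip

{\em Step} 4. Let $e=2$, so that $\deg_1V\ll J^2$. The curve $\Gamma$ lies in a divisor of class
$(h\cdot\Gamma)h$. If $V$ dominated $\ov Y$, we would get
$\psi^*\theta\cdot\Gamma\le(h\cdot\Gamma)\deg_1V$, contrary to (\ref{slope}). So
$V\subset\Gamma\times G$. If $c(V)=1$, then $V=V(\Gamma,W)$ for a curve $W$, by (\ref{dimw}).
If (B) fails, then $\Gamma\times0\subset V$, and so $W=-\psi(\Gamma)$.

Some two of the coordinates $\alpha_2,\beta_1,\beta_2$ map $\Gamma$ onto a curve
$\Gamma'\subset E^2$ that is not a coset. To see this we can assume that $\beta(\Gamma)$ is a coset.
Then $\alpha(\Gamma)$ is not, so $\beta$ is not birational on $\Gamma$, and $\Gamma$ is stable under
$\iota_1$. Also $\alpha_2$ is not constant on $\Gamma$, because $\beta(C_Q)$ never lies in a coset.
Choose $j$ such that $\beta_j$ is not constant on $\Gamma$. The image of $(\alpha_2,\beta_j)$ dominates
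both factors and is stable under $(-1,1)$, so it is not a coset.

Let $d'\ll h\cdot\Gamma$ be the degree of $\Gamma'$. A group of translations preserving $\Gamma'$ has
order at most $\Gamma'^2\ll d'^2$. The map from $\Gamma'$ to its image under multiplication by $(n,n')$ or
$(n',n')$ therefore has degree $O(d'^2)$. Hence $\theta\cdot W\gg k/d'$, and
$\deg_1V=(h\cdot\Gamma)(\theta\cdot W)\gg k$. This contradiction proves (B).

Finally, suppose that $\ov Y\times0\subset V$. Then $e\ge3$ by the above, and the bound
$M^{c(V)}\deg_2V\ll J^{5-e}$ forces $e=3$, $c(V)=1$ and $\deg_2V\ll J^{1/2}$. By (\ref{dimw})
the variety $w(V)$ is a surface, so it equals $-\psi(\ov Y)$. The general fibres of $V\to\ov Y$ then show that
$\psi(\ov Y)$ is covered by curves of $\theta$-degree $O(J^{1/2})$. By Lemma \ref{stab} the map
$\ov Y\to\psi(\ov Y)$ has bounded degree. So $\ov Y$ is covered by curves of
$\psi^*\theta$-degree $O(J^{1/2})$, contrary to (\ref{slope}). This proves (A). QED

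\section{Orbits modulo $p$}

Let $a,b\in\F_p$ with $\Phi(a,b)\ne0$. Let $E^\pm\subset E(\ov\F_p)$ be the subgroup on which the
Frobenius acts by $\pm1$. A point $\xi\in X_0(\F_p)$ is represented by a pair $(P,Q)$ in
$E^+\times E^+$ or $E^-\times E^-$. We write $H(\xi)=\langle P,Q\rangle$.

Let $\Lambda$ be the group of automorphisms of $X$ generated by $\GL_2(\Z)$ and $\sigma$. Call a subset
$\Omega\subset X_0(\F_p)$ {\em stable} if, together with a point $\xi$, it contains
$\Lambda\xi\cap X_0$ and all the points $\xi'$ with $H(\xi')=H(\xi)$.

\begin{theo} \label{modp}
If $\Phi$ is suitably chosen, the only non-empty stable set is $X_0(\F_p)$.
\end{theo}

We need three lemmas. Let $\Omega\ne\emptyset$ be stable, and put $\cH=\{H(\xi):\xi\in\Omega\}$.
For $H\simeq\Z/m\times\Z/n$ with $m\mid n$ write $m(H)=m$. Then $H$ contains $E[m]$, and is determined
by $m$ and the cyclic group $mH$ of order $|H|/m^2$. We also recall that $E$ has $O(t^2)$
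subgroups of order at most $t$.

Call a generating pair $(P,Q)$ of $H$ {\em marked} if $m(H)Q=0$. Marked pairs are useful because
they lie on few of the curves $E\times Q$. Let $\eta>0$ be a small constant. The number
of marked pairs is at least
$$|{\rm Aut}(H)|\ \ge\ |H|\,m(H)^2\prod_{\ell\mid n}(1-1/\ell)^2\ \gg_\eta\ |H|^{1-\eta}m(H)^2,$$
and only $O(m(H)^2)$ of them lie outside $\alpha(Y)$. If $y\in Y$ and $\alpha(y)$ generates a
member of $\cH$, then so does $\beta(y)$. Hence for any set $\cC\subset\cH$ of groups whose orders
are large in terms of $\eta$ we have
\begin{equation}
\sum_{H\in\cC}|H|^{1-\eta}m(H)^2\ \ll_\eta\ \sum_{H'\in\cH}I(\cC,H'). \label{count}
\end{equation}
Here $I(\cC,H')$ is the number of $y\in Y$ such that $\alpha(y)$ is a marked pair of a member of
$\cC$ and $\beta(y)\in H'\times H'$.

\begin{lem} \label{small}
Some $H\in\cH$ has order greater than $p^{1/20}$.
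\end{lem}
{\em Proof} Suppose not. Divide $\cH$ into classes $\cC$ by the conditions
$$\mu\le m(H)<2\mu,\qquad\kappa\le|H|<2\kappa,$$
where $\mu$ and $\kappa$ are powers of $2$. For a non-empty class we have
\begin{equation}
\mu^2<2\kappa,\qquad|\cC|\ll\mu(\kappa/\mu^2)^2. \label{class}
\end{equation}
Let $\Psi$ be the maximum of $|\cC|\kappa^{4/5}$ over all classes. We first show that $\Psi$ is bounded.

Suppose that $\Psi$ is large. All non-empty classes have $\kappa\le\Psi^{5/4}$, so there are
$O(\log^2\Psi)$ of them. Call a class {\em heavy} if $|\cC|\kappa^{4/5}\ge\Psi^{1-3\eta}$.
For a heavy class $\kappa$ is large, by (\ref{class}). Put $v=\min(|\cC|,\mu)$. The second
coordinates of the marked pairs from $\cC$ take $O(v\mu^2)$ values, so Proposition \ref{family} gives
$I(\cC,H')\ll(v\mu^2|H'|)^{4/5}$. Dividing (\ref{count}) by $(v\mu^2)^{4/5}$ we obtain
\begin{equation}
|\cC|\,\kappa^{4/5-\eta}\,(\kappa/\mu^2)^{1/5}(\mu/v)^{4/5}\ \ll_\eta\
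\sum_{H'\in\cH}|H'|^{4/5}\ \ll\ \Psi\log^2\Psi. \label{key}
\end{equation}
Both $\kappa/\mu^2$ and $\mu/v$ are at least $1/2$, so both are at most $\Psi^{O(\eta)}$.
Together with (\ref{class}) this shows that every heavy class satisfies
$$\kappa=\mu^2\Psi^{O(\eta)},\qquad|\cC|=\mu\Psi^{O(\eta)},\qquad\mu=\Psi^{5/13+O(\eta)}.$$
Thus the largest exponent $n_0$ of a group in a heavy class is $\Psi^{5/13+O(\eta)}$.

Now let $\cC$ be a class that attains the maximum $\Psi$. The left side of (\ref{key}) is then
$\gg\Psi^{1-2\eta}$, while the classes that are not heavy contribute
$O(\Psi^{1-3\eta}\log^2\Psi)$ to the sum. So (\ref{count}) remains true when $H'$ is restricted to
the heavy classes, and when we count only the points $y$ for which $\beta(y)$ generates $H'$.
This gives at least $n_0^{5-O(\eta)}$ points $y\in Y$ such that $\alpha(y)$ and $\beta(y)$ both have
order at most $n_0$. By Proposition \ref{surface} there are only
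$O(n_0^2\cdot n_0^{2.97})$ such points. For small $\eta$ this is a contradiction.

Hence $\Psi$ is bounded, and so are $|\Omega|$ and the orders of the groups in $\cH$. Suppose that
$\xi\in\Omega$ and that $\sigma(\xi)$ lies on an exceptional curve $N'$. The principal congruence
subgroup of level $2$ in $\SL_2(\Z)$ acts transitively on $N'(\F_p)$. So $\Omega$ contains
$\sigma(N'(\F_p))\cap X_0$, which has $p+O(1)$ elements. This is impossible for large $p$, and so
$\sigma(\Omega)\subset\Omega$.

There are only finitely many pairs $u,v$ of torsion points of bounded order on the generic fibre of $A$.
We enlarge $\Phi$ so that each inequality $\sigma(\bar u)\ne\bar v$ among them persists in all fibres.
Then $\sigma(\Omega)\subset\Omega$ contradicts Lemma \ref{finite}. QED

\begin{lem} \label{middle}
Some $H\in\cH$ has order at least $p^{0.99}$.
\end{lem}
{\em Proof} Suppose not. For a fixed $m$ let $\cC$ consist of the groups in $\cH$ of large order
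with $m(H)=m$. By Proposition \ref{curve} we have $I(\cC,H')\ll m^2|H'|^{0.99}$.
As $m$ divides $|E^+||E^-|$, it takes $O_\eta(p^\eta)$ values. Dividing (\ref{count}) by $m^2$ and
summing over $m$ we get
$$\sum_{H\in\cH}|H|^{1-\eta}\ \ll_\eta\ p^\eta\sum_{H\in\cH}|H|^{0.99}.$$
If $\eta$ is small, the terms on the right with $|H|>p^{1/80}$ can be absorbed by the left side.
The other terms contribute $O(p^{\eta+3/80})$. But the left side is at least $p^{(1-\eta)/20}$ by
Lemma \ref{small}. QED

\medskip

The third lemma is a sieve argument of the kind used in \cite{BGS} and in \cite{KNS}.

\begin{lem} \label{large}
Let $H\subset E^\epsilon$ and $H'\subset E^{\epsilon'}$ be subgroups of order at least $p^{0.99}$,
where $\epsilon,\epsilon'$ are signs. There are generating pairs $u$ of $H$ and $u'$ of $H'$ such that
$\gamma_1(\bar u)=\bar u'$.
\end{lem}
{\em Proof} Twisting $C$ by a suitable element of $\langle\iota_1,\iota_2\rangle$ gives a curve
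$C'$ with a map
$$(\alpha,\beta):C'(\F_p)\to(E^\epsilon)^2\times(E^{\epsilon'})^2.$$
By Lemma \ref{mix} the pull-back to $C'$ of the Lang isogeny is geometrically connected. By Weil's
theorem the sum over $C'(\F_p)$ of any non-trivial character of the target is therefore
$O(\sqrt p)$. So $p/i+O(\sqrt p)$ points map to any translate of a subgroup of index $i$.

Let $q\le p^{0.01}$ be the product of the primes up to $t=(\log p)/200$. Choose generating pairs
$u_0$ of $H$ and $u_0'$ of $H'$, and consider the points $y$ that map to
$$(u_0,u_0')+(qH)^2\times(qH')^2.$$
Here the index is $i\ll p^{0.12}$. If $\alpha(y)$ does not generate $H$, it lies in $H_1\times H_1$
for a subgroup $H_1\subset H$ of prime index $\ell>t$. For a given $H_1$ this happens for
$p/(i\ell^2)+O(\sqrt p)$ points. There are either $1$ or $\ell+1$ choices of $H_1$, and in the
second case $\ell\ll\sqrt p$.

So if $H_1$ is unique or if $\ell\le p^{1/3}$, the prime $\ell$ excludes $O(p/(i\ell)+p^{5/6})$ points.
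In the remaining case Proposition \ref{curve} shows that it excludes
$O(\ell(p/\ell)^{2/3})=O(p^{5/6})$ points. The order of $H$ has $O(\log p/\log\log p)$ prime
factors, so $\sum1/\ell=o(1)$, and $o(p/i)$ points are excluded in all. The same holds for $\beta$.
All but $O(1)$ of the remaining points lie over $Y(\gamma_1)$. QED

\medskip

\noindent{\em Proof of Theorem} \ref{modp}. The complement of a stable set is stable.
By Lemmas \ref{middle} and \ref{large} any two non-empty stable sets meet. QED

\section{Approximation at several primes}

Let $a,b\in\Z$ with $\Phi(a,b)\ne0$, and let $S$ be a finite set of primes not dividing $\Phi(a,b)$.

Let $p\in S$. For each $d\in\Q_p^*/\Q_p^{*2}$ the group $E^d(\Q_p)$ of points of the quadratic twist is
profinite. Hence $\GL_2(\Zh)$ acts on $A^d(\Q_p)$ by automorphisms of this $p$-adic Lie group, and
so on its blow-up at the points killed by $2$. The space $X(\Q_p)$ is a quotient of the disjoint union of
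these blow-ups. On the exceptional curves the action is through
$\GL_2(\Z/2)\times{\rm PGL}_2(\Z_p)$ and does not depend on $d$. We thus get a continuous action of
$\GL_2(\Zh)$ on $X(\Q_p)$ that extends the action of $\GL_2(\Z)$.

Let $\tau$ be the automorphism of $X$ given by translating the first factor of $A$ by the
point $(0,0)\in E[2]$. Let $\cG$ be the group of homeomorphisms of $\prod_{p\in S}X(\Q_p)$ generated
by $\GL_2(\Zh)$, $\sigma$ and $\tau$.

\begin{lem} \label{closure}
The closure of $X(\Q)$ in $\prod_{p\in S}X(\Q_p)$ is stable under $\cG$.
\end{lem}
{\em Proof} This is clear for $\sigma$ and $\tau$. An element $g\in\GL_2(\Zh)$ is a limit of integer
matrices $g^{(j)}$ of odd determinant. A point $\xi\in X_0(\Q)$ comes from $A^d(\Q)$ for some $d\in\Q^*$,
and a rational point of an exceptional curve is an element of $A[2](\Q)\times\P^1(\Q)$.
In both cases the rational points $g^{(j)}\xi$ are defined for large $j$ and converge to $g\xi$. QED

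\medskip

Let $\cN_p$ be the normal subgroup of $\cG$ generated by the factor $\SL_2(\Z_p)$ of $\SL_2(\Zh)$.

\begin{prop} \label{local}
For $p\in S$ the group $\cN_p$ acts transitively on $X(\Q_p)$, and acts trivially on $X(\Q_q)$ for all
$q\in S$ with $q<p$.
\end{prop}
{\em Proof} The group $E^d(\Q_q)$ has a pro-$q$ subgroup whose index either divides $4$, or is even and
at most $q+1+2\sqrt q<2p$. This index is prime to $p$. So $\SL_2(\Z_p)$ acts trivially on $X(\Q_q)$,
and so do its conjugates.

The group $\SL_2(\Z_p)$ is transitive on $N(\Q_p)$. Let $\cB$ be the $\cN_p$-orbit containing
$N(\Q_p)$. As $\cN_p$ is normal, its orbits are permuted by $\cG$.

We first show that $\cB$ contains every point whose reduction lies on $N$. Let $\xi_0=\sigma(R\cap N)$.
This is the point $x_1=-b/a$ of $R$, and its reduction lies in $X_0$. The curve $B_2=\sigma(N)$ meets $R$
transversally at $\xi_0$. The automorphism $g_1$ fixes $R$ pointwise and acts on the tangent plane at
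$\xi_0$ by a non-trivial transvection. Hence $g_1(B_2)$ meets $B_2$ transversally at $\xi_0$, and
$\gamma_1(N)$ meets $N$ transversally at $R\cap N$. All this remains true modulo $p$.

The set $\gamma_1(N)(\Q_p)$ lies in one $\cN_p$-orbit and meets $N(\Q_p)$, so it lies in $\cB$. The function
$1/x_1$ is a local equation of $N$ at $R\cap N$. So it takes every value in $p\Z_p$ on the
points of $\gamma_1(N)$ congruent to $R\cap N$. Now a point outside $N$ that reduces into $N$ is given by a pair
$(P,Q)$ in a subgroup of some $E^d(\Q_p)$ isomorphic to $\Z_p$. It can thus be moved by $\SL_2(\Z_p)$ to a
point of $R$ with $1/x_1\in p\Z_p$. If it is congruent to $R\cap N$, then $Q\in\Z_pP$, and this can be done
without changing $x_1$. Our assertion follows.

Let $\cG_1\subset\cG$ be generated by $\GL_2(\Zh)$ and $\sigma$. The group $\GL_2(\Zh)$ preserves
$N(\Q_p)$, so it preserves $\cB$. The orbit $\sigma\cB$ contains $\xi_0$, so it is preserved by the
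matrices
$$(P,Q)\mapsto(P+sQ,\,uQ),\qquad s\in\Zh,\quad u\in\Zh^*,$$
which fix $\xi_0$. It is also preserved by the interchange of $P$ and $Q$, which commutes with $\sigma$.
These matrices generate $\GL_2(\Zh)$. Hence $\cB\cup\sigma\cB$ is stable under $\cG_1$.

Let $\xi\in X(\Q_p)$ reduce into $X_0$. By Gasch\"utz's lemma $\GL_2(\Zh)$ is transitive on the generating
pairs of a finite abelian group. So those reductions of points of $\cG_1\xi$ that lie in $X_0$ form a stable set.
By Theorem \ref{modp} some point of $\cG_1\xi$ is congruent to $\xi_0$. Its image under $\sigma$ reduces into
$N$, and so lies in $\cB$. Thus $\xi\in\cB\cup\sigma\cB$. This applies to the point $x_1=-2b/a$ of $R$,
which is fixed by $\sigma$. Therefore $\sigma\cB=\cB$, and $\cB$ contains all the points that reduce into
$X_0$. It follows that $\tau\cB=\cB$, so $\cB$ is stable under $\cG$.

Finally, let $\xi$ reduce into an exceptional curve. Using $\GL_2(\Z)$ and $\tau$ we can assume that this
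curve is $N$ or $N_{\rho\rho'}$. In the first case $\xi\in\cB$. In the second case we can move the reduction
to any $\F_p$-point of $N_{\rho\rho'}$. Since $\sigma(N_{\rho\rho'})=B_4$, we can then move it into $X_0$.
Hence $\cB=X(\Q_p)$. QED

\begin{theo} \label{main}
There is a non-zero polynomial $\Phi$ in two variables over $\Z$ with the following property.
If $a,b\in\Z$ and $\Phi(a,b)\ne0$, then the rational points of the Kummer surface {\rm(\ref{X})} are dense
in $\prod_{p\,\nmid\,\Phi(a,b)}X(\Q_p)$.
\end{theo}
{\em Proof} Let $S=\{p_1<\cdots<p_s\}$. By Proposition \ref{local} we can use $\cN_{p_j}$ to change the
$j$-th coordinate of a point of $\prod_{p\in S}X(\Q_p)$ at will, leaving the earlier coordinates fixed.
So $\cG$ is transitive on this product. The closure of $X(\Q)$ is stable under $\cG$ by Lemma \ref{closure},
and is not empty because $N\simeq\P^1_\Q$. Hence it is the whole product. QED

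\begin{cor} \label{wwa}
There is a finite set ${\cal J}\subset\Q$ such that $\Kum(E\times E)$ satisfies weak weak approximation
for every elliptic curve $E$ over $\Q$ that has a rational point of order $2$ and $j(E)\notin{\cal J}$.
\end{cor}
{\em Proof} Write $E$ as $y^2=x(x^2+ax+b)$ with $a,b\in\Z$. Replacing $(a,b)$ by $(da,d^2b)$ for a non-zero
integer $d$ replaces $E$ by a quadratic twist and does not change $X$. So Theorem \ref{main} applies
unless $\Phi(da,d^2b)$ vanishes identically in $d$. This happens for only finitely many values of
$a^2/b$, and $a^2/b$ determines $j(E)$. QED

\end{document}
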